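# Hyperbolic Automorphisms of Rational Surfaces

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

Let $f$ be an automorphism of a compact complex surface, with positive entropy. We ask whether $f$ can satisfy Smale's Axiom A, which means that the nonwandering set is uniformly hyperbolic and periodic points are dense in it. For rational maps of the sphere and for Hénon maps, the hyperbolic maps are the basic examples of the theory. On compact surfaces the only examples so far, to our knowledge, are the linear maps of tori and, in an orbifold sense, their Kummer quotients. Ghys [G] showed that there are no other Anosov examples. Here we show that rational surfaces carry many Axiom A automorphisms.

Our starting point is the family $f_{a,b}(x,y)=\big(y,\frac{y+a}{x+b}\big)$ of Bedford and Kim [BK1]. For $n\ge7$, let $\lambda_n>1$ be the largest root of $\chi_n(t)=t^{n+1}(t^3-t-1)+t^3+t^2-1$, and set
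$$a=\frac{t-t^3-t^4}{(1+t)^2},\qquad b=\frac{1-t^5}{t^2+t^3},\qquad t=\lambda_n. \tag{0.1}$$
Then $f_{a,b}$ is an automorphism, of entropy $\log\lambda_n$, of a blowup $\mathcal X_{a,b}$ of $\mathbf P^2$ at $n+3$ points, and it preserves a cuspidal cubic. McMullen [M] also constructed these maps. He showed that $\log\lambda_7$ is the least positive entropy of any surface automorphism, and that the Fatou set of the inverse map has full volume.

Bedford and Kim showed that the real points carry all of the entropy. The topology of the real maps has since been studied in [DK], [KK], [K] and [KP], where it is related to pseudo-Anosov classes. Maximal real entropy does not by itself give hyperbolicity, as the Hénon maps of [BS] show. Structurally stable smooth diffeomorphisms of rational surfaces, which are not holomorphic, are constructed in [WW].

**Theorem A.** *For every $n\ge7$, the automorphism $f_{a,b}$ given by (0.1) satisfies Axiom A and the no cycle condition. Its nonwandering set consists of a source, an isolated saddle, a nonreal attracting 2-cycle, and a mixing basic set contained in the real locus.*

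This determines the manifolds on which hyperbolicity is possible.

**Theorem B.** *A closed, connected 4-manifold has a complex structure with an Axiom A automorphism of positive entropy if and only if it is diffeomorphic to $\mathbf T^4$ or to $\mathbf P^2\#N\overline{\mathbf P}{}^2$ with $N\ge10$.*

We deduce Theorem A from a result about a larger family. Fix $m\ge3$ integers $p_i\ge2$ with $\sum(1-1/p_i)>2$. Write $[j]=1+t+\dots+t^{j-1}$, and define $t>1$ and $\mu_i$ by
$$\mu_i=1-\frac1{[p_i]},\qquad \mu_1+\dots+\mu_m=1+t. \tag{0.2}$$
This $t$ is the growth rate of the reflection group of a hyperbolic polygon with angles $\pi/p_i$ (see [F]). Given distinct points $r_1,\dots,r_m\in\mathbf C$, define $f(x,y)=(y,z)$ by
$$\frac1{y-x}+\frac t{y-z}=\sum_{i=1}^m\frac{\mu_i}{y-r_i}. \tag{0.3}$$
We will see that $f$ is an automorphism, of entropy $\log t$, of a rational surface $\mathcal X$, with an invariant curve $C=\Delta\cup C_1\cup\dots\cup C_m$. For $m=3$ these are quadratic maps preserving three concurrent lines, of the kind found in [M] and [D].

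**Theorem C.** *Suppose that the $r_i$ are real.*

*(i) The chain recurrent set of $f$ is the disjoint union of a normally repelling curve of fixed points $\Delta$, $m$ saddle fixed points, an attracting 2-cycle, and a mixing hyperbolic basic set $\Lambda$.*

*(ii) $\Lambda$ is the support of the measure of maximal entropy. It lies in the real surface $\mathcal X_R$ and attracts every point of $\mathcal X_R- C$.*

*(iii) The forward Fatou set is the basin of the 2-cycle. Its two components are biholomorphic to $\mathbf C^2$. In $\mathcal X- C$ they have a common boundary, which is a real $C^1$ hypersurface.*

*(iv) If $m=3$, then $\Delta$ can be blown down, and the resulting automorphism satisfies Axiom A and the no cycle condition. If $m\ge4$, then (i) persists for nearby complex $r_i$, which gives a family with $m-3$ moduli.*

Part (iii) may be compared with [BK2], where it is shown that the Julia set of a complex Hénon map is never $C^1$. We do not treat the real maps of [BK1] whose invariant cubic is reducible, and we make no claim about strong transversality.

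The proof uses no cone fields or Markov partitions. In §1 we construct $\mathcal X$. In §2 we show that all orbits outside $C$ approach a compact set $K$, which obeys the maximum principle and is minimal among invariant sets that do so. In §3 we show that, on $K$, the coordinates $x$ and $y$ never lie in the same half plane. In §4 we deduce that the nonreal points of $K$ converge to a sink. Expansion then follows in §5 from a Schwarz lemma, as it does for a Blaschke product. The theorems are assembled in §6.

## §1. The Automorphisms.

With $t=e^{2\vartheta}$, equation (0.2) becomes
$$\sum_i\frac{\sinh (p_i-1)\vartheta}{\sinh p_i\vartheta}=2\cosh\vartheta. \tag{1.1}$$
Both sides are even. For $\vartheta\ge0$ the left side decreases from $\sum(1-1/p_i)>2$, and the right side increases from $2$ to $\infty$. So (0.2) has exactly two positive solutions, $t>1$ and $1/t$.

The weights on the two sides of (0.3) have the same sum. Hence (0.3) is unchanged when one Möbius transformation is applied to $x,y,z$ and all the $r_i$.

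Let $\mathcal Y$ be the blowup of $\mathbf P^1\times\mathbf P^1$ at the points $(r_i,r_i)$. Let $C_i$ be the exceptional fibers, and let $\Delta$ be the strict transform of the diagonal. On $C_i$ we use the coordinate $\beta=(x-r_i)/(x-y)$. Let $\pi:\mathcal X\to\mathcal Y$ be the blowup of the points
$$q_{i,j}=\{\beta=[j]/[p_i]\}\in C_i,\qquad 1\le j\le p_i-1,$$
with exceptional fibers $E_{i,j}$. Let $E_{i,0}$ and $E_{i,p_i}$ be the strict transforms of $\{x=r_i\}$ and $\{y=r_i\}$; they meet $C_i$ at $\beta=0$ and $\beta=1$. We keep the names $\Delta$ and $C_i$ for the strict transforms in $\mathcal X$, and $C$ denotes their union.

**Proposition 1.1.** *The map $f$ is an automorphism of $\mathcal X$, and $f(E_{i,j})=E_{i,j-1}$ for $1\le j\le p_i$. It fixes $\Delta$ pointwise, with multipliers $1$ and $t$. It preserves $C_i$ and has one more fixed point $s_i\in C_i$, with multipliers $1/t$ along $C_i$ and $t^{p_i}$. The form $\eta=dx\wedge dy/(x-y)^2$ has divisor $-2\Delta-\sum C_i$, and $f^*\eta=t^{-1}\eta$.*

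*Proof.* For $c\notin\{r_i\}$, $f$ maps the line $\{y=c\}$ to the line $\{x=c\}$ by a Möbius transformation $x\mapsto z$. This transformation depends holomorphically on $c$, and it fixes $c$ with derivative $-t$. The case $c=\infty$ follows by Möbius invariance.

Near $\{y=r_i\}$, the surface $\mathcal Y$ is the blowup of (disk)$\times\mathbf P^1$, with coordinates $(y,\beta)$, at the point $(r_i,1)$. Near $\{x=r_i\}$, it is the blowup of (disk)$\times\mathbf P^1$, with coordinates $(x,\beta)$, at $(r_i,0)$. Multiplying (0.3) by $y-r_i$, we find
$$t\,\beta\circ f=\beta-\frac1{[p_i]}+(y-r_i)\sum_{l\ne i}\frac{\mu_l}{y-r_l}.$$
So $f$ is a biholomorphism between these two products. Over $r_i$ it sends $[j]/[p_i]$ to $[j-1]/[p_i]$ for $1\le j\le p_i$. Thus it matches the centers of blowup, and it lifts to $\mathcal X$.

The finite fixed point on $C_i$ is $\beta=-1/(t^{p_i}-1)$. The normal multiplier there is $(y-r_i)/(x-r_i)=1-1/\beta=t^{p_i}$. The divisor of $\eta$ is read off from the blowups. Differentiating (0.3) and wedging with $dy$ gives $f^*\eta=t^{-1}\eta$. ∎

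Let $W\subset H^2(\mathcal X,\mathbf R)$ be the orthogonal complement of the components of $C$. It is invariant under $f_*$. Let $F_0$ and $F_1$ be the classes of the fibers of $x$ and $y$. For $\alpha\in W$, put $d_k=\alpha\cdot F_k$ and $e_{i,j}=\alpha\cdot E_{i,j}$. The total transforms of $\{x=r_i\}$, of $\{y=r_i\}$ and of the diagonal give
$$d_0=\sum_{j=0}^{p_i-1}e_{i,j},\qquad d_1=\sum_{j=1}^{p_i}e_{i,j},\qquad d_0+d_1=\sum_i\sum_{j=1}^{p_i-1}e_{i,j}. \tag{1.2}$$
The classes $F_0$, $F_1$, $C_i$ and $E_{i,j}$, $0<j<p_i$, form a basis of $H^2$. So every solution of (1.2) comes from a unique $\alpha\in W$, and $\alpha$ is determined by the $e_{i,j}$ with $j<p_i$. The action on $W$ is given by
$$f_*\alpha\cdot E_{i,j-1}=\alpha\cdot E_{i,j},\qquad 1\le j\le p_i. \tag{1.3}$$

**Proposition 1.2.** *The positive eigenvalues of $f_*$ on $W$ are $t$ and $1/t$. In particular, $W$ contains no nonzero invariant class.*

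*Proof.* For $u>0$, we have $f_*\alpha=u\alpha$ exactly when $e_{i,j}=d_0u^j/(1+u+\dots+u^{p_i-1})$ for all $i,j$. If $d_0\neq0$, the last equation of (1.2) is then (0.2), with $u$ in place of $t$. ∎

We now recall some general facts about surface automorphisms (see [C2], [DS]). The numbers $t^{\pm1}$ are the only eigenvalues of $f^*$ off the unit circle, they are simple, and the entropy is $\log t$. There are nef classes $\theta^\pm$ with $f^*\theta^\pm=t^{\pm1}\theta^\pm$ and $\theta^+\cdot\theta^->0$. They contain positive closed currents $T^\pm$ with continuous local potentials, and $f^*T^\pm=t^{\pm1}T^\pm$. We also need the following theorem of Dinh and Sibony [DS]:
$$T^\pm\text{ is the only positive }dd^c\text{-closed }(1,1)\text{-current in the class }\theta^\pm. \tag{1.4}$$

**Proposition 1.3.** *Every periodic curve is contained in $C$. There are a Kähler form $\omega$ on $\mathcal X$ and a continuous function $\phi$ on $\mathcal X- C$, tending to $-\infty$ at $C$, such that*
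$$dd^c\phi=\omega-T^+-T^-\quad\text{on }\mathcal X- C. \tag{1.5}$$

*Proof.* Put $\theta=\theta^++\theta^-\in W$. By the Hodge index theorem, $\theta^\perp$ is negative definite. So $H^2$ is the direct sum of $W$ and the span of the components of $C$, and only finitely many irreducible curves lie in $\theta^\perp$. These curves are permuted by $f$, and they include all periodic curves.

Let $D'$ be the sum of those which are not in $C$. Its class is invariant. By Proposition 1.2, $D'\equiv D_1-D_2$, where $D_1,D_2\ge0$ are supported on $C$ and have no common component. Then $D_1^2=D_1\cdot(D'+D_2)\ge0$. So $D_1=0$, and hence $D'=0$.

By negative definiteness, there is an effective divisor $D$ with support $C$ which has negative degree on each component of $C$. By Kodaira's lemma, $\theta$ is the sum of an ample class and an effective $\mathbf R$-divisor $N$. For small $\epsilon>0$, the class $\theta-\epsilon D$ is therefore positive on every curve outside $N$. It is positive on the components of $N$ by the first part of the proof, and its square is positive. By Nakai's criterion [L], it contains a Kähler form $\omega$. We now solve $dd^c\phi=\omega+\epsilon[D]-T^+-T^-$. ∎

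## §2. The Global Attractor.

Let $\mathcal N$ be the set of points $w$ with $f^{-k}w\to C$ as $k\to\infty$, and put $K=\mathcal X-\mathcal N$.

**Lemma 2.1.** *$K$ is compact, invariant, disjoint from $C$, and of zero volume. Further, $f^k\to K$ uniformly on compact subsets of $\mathcal X- C$.*

*Proof.* Fix a Hermitian metric, and let $J_k$ be the modulus of the Jacobian of $f^k$. The function $\varrho=1/\|\eta\|$ vanishes exactly on $C$, and $\varrho\circ f^k=t^kJ_k\,\varrho$.

At each fixed point in $C$ we have $J_1>1$. An orbit in $C_i$ spends a bounded time away from the two fixed points. So $J_k$ has a positive lower bound on $C$, independent of $k\ge0$. Thus for some $k$ we have $\varrho\circ f^k\ge2\varrho$ near $C$.

It follows that $\mathcal N$ is open and that $f^{-k}\to C$ locally uniformly on $\mathcal N$. This gives all the statements except the one about volume. For that we argue as in [M]: the integral $\int_K\eta\wedge\bar\eta$ is finite and equals $t^{-2}$ times itself. ∎

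**Proposition 2.2.** *We have $K=\operatorname{supp}T^-$, and $\operatorname{supp}T^+\not\subset K$.*

*Proof.* Let $\mathcal N_0$ be the open set where $f^{-k}\to\Delta$. Since $\Delta$ is fixed pointwise and is normally repelling, the maps $f^{-k}$ converge locally uniformly on $\mathcal N_0$. So $T^-=t^{-k}(f^{-k})^*T^-$ has arbitrarily small local potentials there, and it vanishes on $\mathcal N_0$. The rest of $\mathcal N$ is the union of the unstable manifolds $W^u(s_i)$. This is a countable union of disks, and it carries no mass because the potentials of $T^-$ are bounded. Hence $\operatorname{supp}T^-\subset K$.

Conversely, let $V$ be a small ball disjoint from $C\cup\operatorname{supp}T^-$, and write $T^+=dd^cv$ on $V$ with $v$ bounded and continuous. By (1.5), the functions $\phi\circ f^{-k}+t^{-k}v$ are plurisubharmonic (psh) on $V$. They are uniformly bounded above, and they tend to $-\infty$ on $V\cap\mathcal N$, which has full measure. By the submean inequality they tend to $-\infty$ everywhere on $V$. So $V\subset\mathcal N$.

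Finally, let $\psi:\mathbf C\to\mathcal N$ parametrize $W^u(s_1)$. If $\operatorname{supp}T^+\subset K$, then by (1.5), $\phi\circ\psi$ is a nonconstant subharmonic function on $\mathbf C$ which is bounded above. This is impossible. ∎

Following [Sl], we call a locally closed set $Z\subset\mathcal X$ a *local maximum set* if no smooth, strictly psh function, defined near a point of $Z$, has a local maximum on $Z$ at that point. We write $bZ=\overline Z- Z$.

**Lemma 2.3.** *(a) The set $K$, and the closure of any nonconstant entire curve, are local maximum sets. So is any relatively open subset of a local maximum set.*

*(b) Let $Z$ be a local maximum set contained in an open set which is biholomorphic to a bounded domain in $\mathbf C^2$. Let $u:\overline Z\to[-\infty,\infty)$ be continuous. Suppose that near each point of $Z$ where it is finite, $u$ is a maximum of finitely many smooth psh functions. Then $u\le\max_{bZ}u$.*

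*Proof.* (a) Suppose that a strictly psh $u$ has a local maximum at a point $w$ of one of the two sets. We may assume that the maximum is strict. Compose $u$ with a convex increasing function which vanishes exactly on $(-\infty,u(w)-\epsilon]$, and extend by zero. We obtain a smooth function $v$ which is psh near the set and strictly psh near $w$. This contradicts $\int dd^cv\wedge T^-=0$ in the first case, and Liouville's theorem in the second. The last assertion is clear.

(b) Otherwise, for small $\epsilon>0$, the function $u+\epsilon\|z\|^2$ would attain its supremum over $Z$ at a point of $Z$. ∎

**Proposition 2.4.** *Let $Z\subset K$ be a nonempty, compact local maximum set with $f^l(Z)=Z$ for some $l\ge1$. Then $Z=K$.*

*Proof.* We use the duality argument of [Su] and [BeS]. The positive $(1,1)$-currents of mass one supported on $Z$ form a compact convex set. If none of them were $dd^c$-closed, the Hahn–Banach theorem would give a smooth function $u$ with $\langle S,dd^cu\rangle>0$ for all such currents $S$. Then $u$ would be strictly psh near $Z$, which is impossible at a maximum point of $u|_Z$.

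So the classes of positive $dd^c$-closed currents supported on $Z$ form a nonzero convex cone with compact base. This cone is preserved by $f^l_*$, and it lies in $W$ because $Z\cap C=\emptyset$. By Brouwer's theorem it contains an eigenvector $\alpha$ of $f_*^l$. The eigenvalue is positive, so it is $1$, $t^{-l}$ or $t^l$.

In the first case, $\sum_{j<l}f^j_*\alpha$ is an invariant class of positive mass, contrary to Proposition 1.2. In the other two cases, (1.4) shows that $Z$ contains the support of $T^+$ or of $T^-$. By Proposition 2.2, $Z=K$. ∎

## §3. Interlacing.

From now on the $r_i$ are real. Let $\tau$ be complex conjugation on $\mathcal X$, and let $\mathbf H^\pm$ be the upper and lower half planes. We count $\infty$ as real.

We will locate $K$ by approximating $T^-$ with rational curves which avoid $\Delta$. To obtain such curves we let the coefficients of (0.3) vary with time. This deformation comes from the linear action of the Weyl group on anticanonical pairs, as in [M] and in the theory of discrete Painlevé equations [Sa].

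Put
$$\sigma_k=t^k-t^{-k},\qquad A_{i,k}=\frac{t^{k+p_i}+t^{-k}}{t^{p_i}-1},\qquad \nu_{i,k}=A_{i,k}-A_{i,k+1-p_i}=\mu_i(t^k-t^{-k-1}).$$
Then $A_{i,k}$ is a strictly increasing function of $|k+p_i/2|$, and
$$A_{i,k}-A_{i,k-p_i}=\sigma_k,\qquad \sum_i\nu_{i,k}=\sigma_k+\sigma_{k+1}. \tag{3.1}$$
Define rational functions $g_k(s)$ by $g_0(s)=s$ and
$$\frac{\sigma_k}{g_k-g_{k-1}}+\frac{\sigma_{k+1}}{g_k-g_{k+1}}=\sum_i\frac{\nu_{i,k}}{g_k-r_i},\qquad k\ge0. \tag{3.2}$$
The first term is absent for $k=0$, since $\sigma_0=0$. By (3.1), this recurrence is Möbius invariant.

We call a real rational function a *Pick function* if it maps $\mathbf H^+$ into $\mathbf H^+$. A Pick function takes real values only at real points, and it takes them simply. A nonconstant real rational function is a Pick function exactly when its poles are real and simple and it is increasing near each of them.

**Lemma 3.1.** *For every $k\ge0$, $(-1)^kg_k$ is a Pick function. For $k\ge1$, we have $g_k(s)=g_{k-1}(s)$ only if the common value is one of the $r_i$.*

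*Proof.* Assume both statements up to the index $k$. Let
$$h=\sum_i\frac{\nu_{i,k}}{g_k-r_i}-\frac{\sigma_k}{g_k-g_{k-1}}.$$
At a pole of $g_k$ we have $hg_k\to\sigma_{k+1}$, by (3.1). So $h$ is nonconstant, and $g_{k+1}=g_k-\sigma_{k+1}/h$ is a well defined rational function.

The poles of $h$ occur only where $g_k\in\{r_i\}$. So $g_{k+1}(s)\ne g_k(s)$ whenever $g_k(s)$ is finite and is not one of the $r_i$. By Möbius invariance, this also holds when $g_k(s)=\infty$. This proves the second statement for $k+1$.

Now suppose that $g_k(s)=r_i$, and drop the index $i$. Let $l\ge0$ be minimal with $g_l(s)=\dots=g_k(s)=r$. We say that a *run* of the value $r$ starts at $l$. Put $\beta_j=(g_{j-1}-r)/(g_{j-1}-g_j)$. For $l\le j\le k$, multiply the $j$-th equation (3.2) by $g_j-r$. This gives
$$\sigma_j(1-\beta_j(s))+\sigma_{j+1}\beta_{j+1}(s)=A_j-A_{j+1-p},$$
and the first term vanishes for $j=l$. By (3.1) and induction on $j$,
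$$\beta_j(s)=\frac{A_l-A_{j-p}}{A_j-A_{j-p}},\qquad l<j\le k+1. \tag{3.3}$$

Recall that $g_j-r=(1-1/\beta_j)(g_{j-1}-r)$, and that $g_{j-1}-r$ has a simple zero at $s$. If $j<l+p$, then $A_{j-p}<A_l<A_j$, so $0<\beta_j(s)<1$ and $g_j(s)=r$. If $j=l+p$, then $\beta_j(s)=0$ and $g_j(s)\ne r$. Thus a run ends after exactly $p$ terms. In particular $k<l+p$, and $0\le\beta_{k+1}(s)<1$.

Since $h=\sigma_{k+1}\beta_{k+1}/(g_k-r)$, every pole of $h$ is real and simple, and $(-1)^{k+1}h$ is increasing near it. So $(-1)^{k+1}h$ is a Pick function, and hence so is $(-1)^k(g_k-g_{k+1})$. The functions $g_k$ and $g_{k+1}$ have no common pole. Therefore $(-1)^{k+1}g_{k+1}$ is either a Pick function or a constant.

A constant outside $\{r_i\}$ is excluded by the second statement, since $g_k$ is onto. The constant $r_i$ would give $\beta_{k+1}\equiv1$, which we have also excluded. ∎

**Theorem 3.2.** *There is no point of $K$ at which $x$ and $y$ lie in the same open half plane.*

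*Proof.* For $k\ge1$, let $\gamma_k:\mathbf P^1\to\mathcal Y$ be the lift of $(g_{k-1},g_k)$. Let $n_{i,l}$ be the number of points $s$ at which a run of $r_i$ starts at $l$, with $n_{i,l}=0$ for $l<0$. Put
$$d_0=\deg g_{k-1},\qquad d_1=\deg g_k,\qquad e_{i,j}=n_{i,k-p_i+j}\quad(0\le j\le p_i).$$
Since runs have length $p_i$, the first two equations of (1.2) hold.

By Lemma 3.1 and (3.3), the curve $\gamma_k$ avoids $\Delta$. It crosses $C_i$ transversally, and for $0<j<p_i$ it passes $e_{i,j}$ times through the point
$$q_{i,j}^k=\Big\{\beta=\frac{A_{i,k-p_i+j}-A_{i,k-p_i}}{A_{i,k}-A_{i,k-p_i}}\Big\}.$$
These are all of its intersections with $C_i$. So the third equation of (1.2) holds, since it says that $\gamma_k\cdot\Delta=0$. Note that $q^k_{i,j}\to q_{i,j}$ as $k\to\infty$.

We obtain classes $\alpha_k\in W$ such that $\pi_*\alpha_k$ is the class of $\gamma_k$. By (1.3), $\alpha_{k+1}=f_*\alpha_k$. If the $\alpha_k$ were bounded, their averages would accumulate at an invariant class $\alpha\in W$ with $\alpha\cdot F_0\ge1$, contrary to Proposition 1.2. Since $f_*$ is an isometry of the negative definite space $\{\theta^+,\theta^-\}^\perp$, it follows that $t^{-k}\alpha_k\to c\,\theta^-$ with $c>0$.

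Let $S$ be a limit point of the currents $t^{-k}\gamma_{k*}[\mathbf P^1]$ on $\mathcal Y$. Its class is $c\,\pi_*\theta^-$. By upper semicontinuity, its Lelong number at $q_{i,j}$ is at least $c\,\theta^-\cdot E_{i,j}$. So
$$\pi^*S-c\sum_i\sum_{0<j<p_i}(\theta^-\cdot E_{i,j})\,[E_{i,j}]$$
is a positive closed current in the class $c\,\theta^-$. By (1.4) it equals $c\,T^-$, and hence $\pi(K)\subset\operatorname{supp}S$. By Lemma 3.1, every $\gamma_k$ avoids the open sets $\mathbf H^+\times\mathbf H^+$ and $\mathbf H^-\times\mathbf H^-$. Therefore so does $\operatorname{supp}S$. ∎

The bidisk $\Omega=\mathbf H^+\times\mathbf H^-$ contains no center of blowup, so we regard it as a subset of $\mathcal X$. Put
$$U=K\cap\Omega,\qquad \Lambda=K\cap\mathcal X_R.$$

**Corollary 3.3.** *$K$ is the disjoint union of $\Lambda$, $U$ and $\tau U$. The map $f$ interchanges $U$ and $\tau U$, and $bU=\Lambda$.*

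*Proof.* We first show that for $w\in K$, $x(w)$ is real if and only if $y(w)$ is real. The cases are all alike, so suppose, after a real Möbius change, that $x(w)=0$ and $y(w)\in\mathbf H^-$.

The closure of $\{0\}\times\mathbf H^-$ meets $C$. So there is $y_1\in\mathbf H^-$ with $(0,y_1)\notin K$. Let $\xi$ map $\mathbf H^-$ conformally onto the unit disk, with $\xi(y_1)=0$. Choose $\rho$ with $|\xi(y(w))|<\rho<1$. Choose $\epsilon<1/2$ so that $K$ avoids $\{|x|\le\epsilon,\ |\xi(y)|\le\epsilon\}$.

Let $Z=K\cap\{|x|<\epsilon,\ |\xi(y)|<\rho\}$. By Theorem 3.2, we have $\operatorname{Im}x\ge0$ on $\overline Z$, and so $\operatorname{Im}x+\operatorname{Re}(x^2)\ge|x|^2$ there. For large $M$, the pluriharmonic function
$$-\log|\xi(y)|-M\big(\operatorname{Im}x+\operatorname{Re}(x^2)\big)$$
is therefore larger at $w$ than anywhere on $bZ$. This contradicts Lemma 2.3.

Now let $w\in K-(U\cup\tau U)$. Since $x\circ f=y$, both $x$ and $y$ are real along the whole orbit of $w$. If $w$ does not lie over a point $(r_i,r_i)$, it is real. Otherwise $w\in E_{i,j}- C$ for some $j$. Then $f^jw\in E_{i,0}- C$ does not lie over such a point, so again $w$ is real.

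The identity $x\circ f=y$ also shows that $f$ interchanges $U$ and $\tau U$. Clearly $bU\subset\Lambda$. If a point of $\Lambda$ were not in $\overline U$, then by symmetry $K\subset\mathcal X_R$ near that point. In local coordinates $z$ which are real on $\mathcal X_R$, the strictly psh function $\|\operatorname{Im}z\|^2$ would vanish on $K$. This contradicts Lemma 2.3(a). ∎

## §4. The Attracting Cycle.

**Lemma 4.1.** *There is $\zeta\in\mathbf H^+$ such that $o=(\zeta,\bar\zeta)$ and $\tau o$ form an attracting 2-cycle.*

*Proof.* Since $2\mu_i<1+t$, the function $\sum\mu_i\log\big(|\zeta-r_i|^2/\operatorname{Im}\zeta\big)$ tends to $+\infty$ at the boundary of $\mathbf H^+$. At a minimum point we have
$$\sum_i\frac{\mu_i}{\zeta-r_i}=\frac{1+t}{\zeta-\bar\zeta},$$
so $f$ interchanges $o$ and $\tau o$. In terms of $\omega_i=(\bar\zeta-r_i)/(\zeta-r_i)$, this equation reads $\sum\mu_i\omega_i=0$.

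Differentiating (0.3) at $\tau o$, we get $dx+t\,dz=c\,dy$, where
$$c=\sum\mu_i\big(1-(1-\omega_i)^2\big)=-\sum\mu_i\omega_i^2.$$
At $o$ we get the same equation with $\bar c$. The $\omega_i$ are at least three distinct points of the unit circle, so $|c|<1+t$. Now $Df^2(o)$ has determinant $t^{-2}$ and trace $|c|^2/t^2-2/t$. The trace is real and has modulus less than $1+t^{-2}$. So both eigenvalues lie in the open unit disk. ∎

Let $\mathcal B$ be the basin of this cycle. The cycle is disjoint from $C$, so it lies in $K$, and $o\in U$. Put $\kappa(x)=(x-\zeta)/(x-\bar\zeta)$.

**Theorem 4.2.** *$U\subset\mathcal B$.*

*Proof.* Suppose that $Y=U-\mathcal B$ is nonempty, and let $Z$ be the closure of $Y\cup\tau Y$. This is a compact subset of $K$, invariant under $f$ and $\tau$, and $o\notin Z$. We will show that $Z$ is a local maximum set, which contradicts Proposition 2.4.

*Step 1: $Y$ is a local maximum set.* If not, there are a point $w\in Y$, a small ball $V\Subset\Omega$ about $w$, a number $\epsilon>0$, and a smooth psh function $u$ near $\overline V$ with $u(w)=0$ and $u<-\epsilon$ on $Y\cap\partial V$. Then $L=U\cap\partial V\cap\{u\ge-\epsilon\}$ is a compact subset of $\mathcal B$.

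Let $G=\log\max\big(|\kappa(x)|,1/|\kappa(y)|\big)$. This function is negative on $\Omega$, and its only pole there is $o$. The functions $G\circ f^{2k}$ are negative on $U$, and they tend to $-\infty$ uniformly on $L$. At $w$ they are bounded below by a constant $-M$, because $w\notin\mathcal B$. For large $k$, the function
$$u+\frac{\epsilon}{2M}\,G\circ f^{2k}$$
is thus at least $-\epsilon/2$ at $w$, and at most $-\epsilon$ on $U\cap\partial V$. This contradicts Lemma 2.3 for $U\cap V$.

*Step 2: the real points of $Z$.* By Step 1 and symmetry, it remains to exclude a local maximum of a strictly psh function at a point of $Z\cap\Lambda$. Choose coordinates $z=(z_1,z_2)$ centered at such a point, with $\tau z=\bar z$. Taylor's formula gives a holomorphic quadratic polynomial $P$ with $P(0)=0$, and constants $c>0$ and $0<\rho<1$, such that
$$\operatorname{Re}P(z)\le-c\|z\|^2\qquad\text{for }z\in Z,\ \|z\|\le\rho.$$
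Since $\tau Z=Z$, we may average $P(z)$ with $\overline{P(\bar z)}$. So we may assume that $P$ has real coefficients.

Let $g$ be one of the functions $1,z_1,z_2$, and let $M>0$. The function $|\operatorname{Im}(ge^{MP})|$ vanishes on $\mathbf R^2$, and it is at most $e^{-Mc\rho^2}$ on $Z\cap\{\|z\|=\rho\}$. By Step 1 and Lemma 2.3(b), it is at most $e^{-Mc\rho^2}$ on $Y\cap\{\|z\|<\rho\}$.

Fix $z\in Y$ so close to $0$ that $\operatorname{Re}P(z)>-c\rho^2$. Then
$$\operatorname{Im}\big(g(z)\,e^{iM\operatorname{Im}P(z)}\big)\to0\qquad\text{as }M\to\infty.$$
Taking $g=1$, we get $\operatorname{Im}P(z)=0$. Taking $g=z_1$ and $g=z_2$, we find that $z$ is real. But $Y$ has no real points. ∎

## §5. Hyperbolicity.

**Theorem 5.1.** *$\Lambda$ is a hyperbolic set of saddle type.*

*Proof.* Put $h=-\log|\kappa(x)|$. It is positive on $U$, and it is smooth near $\mathcal X_R$ and vanishes there. By Corollary 3.3, the set $U\cap\{h\ge1\}$ is compact. By Theorem 4.2, there is an even $N$ such that $h\circ f^N\ge2$ on this set.

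We apply Lemma 2.3(b) to $2h-h\circ f^N$ on $U\cap\{h<1\}$. This function vanishes on $\Lambda$, and it is at most $0$ on $U\cap\{h=1\}$. Hence
$$h\circ f^N\ge2h\qquad\text{on }U\cap\{h<1\}. \tag{5.1}$$

Next we compare $h$ with the distance to $\mathcal X_R$. Embed $\mathcal X$ in a projective space over $\mathbf R$, with homogeneous coordinates $\xi_j$. The functions $g=\xi_j\xi_l/\sum\xi_i^2$ are holomorphic near $\mathcal X_R$ and real on it, and they provide local coordinates at each real point. For small $\epsilon$ they are holomorphic near the closure of $U\cap\{h<\epsilon\}$. Lemma 2.3(b) then gives $|\operatorname{Im}g|\le Mh$ on this set, for a large constant $M$. Therefore $h$ is comparable to $\operatorname{dist}(\cdot,\mathcal X_R)$ on $U\cap\{h<\epsilon\}$.

Let $w\in\Lambda$, and choose $w_j\in U$ with $w_j\to w$. Fix $k\ge0$. By (5.1), for large $j$ we have
$$\operatorname{dist}(f^{kN}w_j,\mathcal X_R)\ge c\,2^k\operatorname{dist}(w_j,\mathcal X_R),$$
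where $c>0$ does not depend on $w$ or $k$. Since $f$ preserves $\mathcal X_R$, this gives $\|Df^{kN}(w)\|\ge c\,2^k$.

On the other hand, $|\det Df^k|$ is comparable to $t^{-k}$ on $\Lambda$, because $\eta$ has no zeros or poles there. So on $T\mathcal X_R|_\Lambda$, one singular value of $Df^k$ grows exponentially and the other decays exponentially, uniformly on $\Lambda$.

A uniform exponential gap between singular values over a compact invariant set implies a dominated splitting [BG]. The norms of $Df^k$ on the two line bundles are comparable to the two singular values, so the splitting is hyperbolic. Its complexification is a hyperbolic splitting of $T\mathcal X|_\Lambda$. ∎

Below we use the standard theory of chain recurrence and basic sets, for which see [Sh].

**Proposition 5.2.** *The chain recurrent set of $f$ is $\mathcal R=\Delta\cup\{s_1,\dots,s_m\}\cup\Lambda\cup\{o,\tau o\}$, and $\Lambda$ is a mixing basic set. Further, $\mathcal X$ is the disjoint union of $\mathcal B$, $W^s(\Lambda)$ and $C$.*

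*Proof.* By Lemma 2.1, $\mathcal R\subset C\cup K$. No point of $\mathcal N_0-\Delta$ or of $\mathcal B-\{o,\tau o\}$ is chain recurrent. By Theorem 4.2, it follows that $\mathcal R$ is contained in the stated set.

The set $\Lambda=bU$ is nonempty by Lemma 2.3. So $\mathcal R\cap\Lambda$ is a nonempty hyperbolic set which is open and closed in $\mathcal R$. By shadowing and spectral decomposition, it is a finite union of mixing basic sets for some iterate $f^l$. These sets are distinct chain classes of $f^l$.

Let $w\in\Lambda$ be periodic. Its complex unstable manifold is an entire curve contained in $K$, and it is invariant under an iterate of $f$. By Lemma 2.3 and Proposition 2.4, it is dense in $K$. So there are arbitrarily fine pseudo-orbits of $f^l$ from $w$ to any other periodic point of $\Lambda$. Hence there is only one basic set. Every point of $\Lambda$ has both of its limit sets in this basic set, and so it is chain recurrent.

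Finally, the forward limit set of a point outside $C$ lies in $K$. If it meets $K-\Lambda$, the point belongs to $\mathcal B$. Otherwise the point belongs to $W^s(\Lambda)$. ∎

**Proposition 5.3.** *$W^s(\Lambda)$ is a closed, real $C^1$ hypersurface of $\mathcal X- C$. Its two local sides lie in different components of $\mathcal B$.*

*Proof.* By invariance, it suffices to work near a point $w\in\Lambda$. By Lemma 2.1, an orbit which starts close to $K$ stays close to $K$. So an orbit outside $\mathcal B$ which starts close to $\Lambda$ stays close to $\Lambda$. Near $w$, therefore, $W^s(\Lambda)$ is the union of the local stable disks through $\Lambda\cap W^u_{loc}(w)$. Since $W^u(w)\subset K$, this last set is the real interval in $W^u_{loc}(w)$.

Choose coordinates $(u,v)$, real on $\mathcal X_R$, with $W^u_{loc}(w)=\{v=0\}$. The stable disks are disjoint holomorphic graphs $u=G_s(v)$, with $G_s(0)=s$ real, and they depend continuously on $s$. The stable foliation of a hyperbolic attractor of a smooth surface diffeomorphism is $C^{1+\alpha}$ for some $\alpha>0$ [PT, Appendix 1]. So for real $v$, the maps $s\mapsto G_s(v)$ are uniformly $C^{1+\alpha}$ diffeomorphisms.

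For $\delta>0$, put $Q_\delta(s,v)=(G_{s+\delta}(v)-G_s(v))/\delta$. Let $1/4\le\delta'/\delta\le1/2$. As a function of $v$, the quotient $\delta'Q_{\delta'}/(\delta Q_\delta)$ omits the values $0$ and $1$, and it equals $\delta'/\delta$ at $v=0$. By Schottky's theorem, $Q_{\delta'}/Q_\delta$ is uniformly bounded on a smaller disk. On the real diameter it is $1+O(\delta^\alpha)$. By the two constants theorem, it is $1+O(\delta^{\alpha'})$ on a still smaller disk, for some $\alpha'>0$.

It follows that $Q_\delta$ converges uniformly as $\delta\to0$. By Hurwitz's theorem the limit has no zeros. So $(s,v)\mapsto(G_s(v),v)$ is a $C^1$ embedding.

The two sides of the hypersurface contain the two halves of $W^u_{loc}(w)$. One half lies in $U$ and the other in $\tau U$. Under $f^2$ they converge to $o$ and to $\tau o$, respectively. ∎

## §6. Proofs of Theorems A, B and C.

*Proof of Theorem C.* Part (i) is Propositions 1.1 and 5.2. By (i), all of the entropy is carried by $\Lambda$, and the measure of maximal entropy of a basic set has full support. Together with Lemma 2.1, this gives (ii).

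By Propositions 5.2 and 5.3, $\mathcal B$ is dense. So it meets every Fatou component, and hence it is the whole Fatou set. Its two components are basins of attracting fixed points of $f^2$, so they are biholomorphic to $\mathbf C^2$ [RR]. With Proposition 5.3, this gives (iii).

We have $\Delta^2=2-m$. For $m=3$, blowing down $\Delta$ produces a fixed point with derivative $t\cdot\mathrm{Id}$. The whole chain recurrent set is then hyperbolic, which is equivalent to Axiom A with no cycles.

Now let $m\ge4$, and let the $r_i$ move in $\mathbf C$. The surfaces form a smooth family, and the maps vary continuously in the $C^1$ topology. The inequality $\varrho\circ f^k\ge2\varrho$ of Lemma 2.1 holds on a uniform neighborhood of $C$. So near $C$ the chain recurrent set is still $\Delta\cup\{s_i\}$. Away from $C$, (i) persists by the upper semicontinuity of the chain recurrent set and the stability of basic sets.

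An isomorphism conjugating two of these maps must preserve $\Delta$ and $\bigcup C_i$, by Propositions 1.1 and 1.3. So it identifies the two sets $\{r_i\}$ by a Möbius transformation. This leaves $m-3$ moduli. ∎

*Proof of Theorem A.* In the Appendix we give a real birational map $\Phi:\mathcal X_{a,b}\dashrightarrow\mathcal X$ which conjugates $f_{a,b}$ to the map (0.3) with $(p_1,p_2,p_3)=(2,3,n)$.

We use the following facts from [BK1, §2 and Theorem B.3]. The invariant cubic $S\subset\mathcal X_{a,b}$ is irreducible and anticanonical, so $S^2=6-n<0$. Its cusp is a fixed point with multipliers $t^2,t^3$. It has one other fixed point, with multipliers $t^{-1},t^n$. All remaining points of $S$ tend to the cusp in backward time.

The characteristic polynomial of $f_{a,b}^*$ is $\chi_n$, and $\chi_n'(1)=6-n\neq0$. So any invariant curve is numerically a positive multiple of $S$, and therefore contains $S$. Hence $S$ is the only periodic irreducible curve. The divisor of $\Phi^*\eta$ is invariant, so it equals $-S$.

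The curves contracted by $\Phi$ or $\Phi^{-1}$ are periodic, so they lie in $S$ or in $C$. They are thus poles of our 2-form, and a pole can only be contracted to a point of the polar set. It follows that $\Phi$ has no exceptional curves or points of indeterminacy outside $S$, and $\Phi^{-1}$ has none outside $C$. Since $\Phi$ matches the two forms, it restricts to an isomorphism $\mathcal X_{a,b}- S\to\mathcal X- C$.

By Lemma 2.1 and Proposition 5.2, the chain recurrent set of $f_{a,b}$ consists of the two fixed points on $S$ together with $\Phi^{-1}(\Lambda\cup\{o,\tau o\})$. This set is hyperbolic. ∎

*Proof of Theorem B.* Linear maps give examples on $\mathbf T^4$, and Theorem A gives examples for every $N=n+3\ge10$.

Conversely, by Cantat [C1], a compact complex surface with an automorphism of positive entropy is either rational, or else its minimal model is a torus, a K3 surface or an Enriques surface. In the rational case it is a blowup of $\mathbf P^2$ at $N\ge10$ points, by Nagata's theorem (see [M]).

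In the other cases, a pluricanonical form gives a finite invariant measure of full support. So every point is nonwandering, and Axiom A means that the automorphism is Anosov. By Ghys [G], a compact complex surface with a holomorphic Anosov diffeomorphism is a torus. ∎

## Appendix. The Linear Fractional Recurrence.

Take $(p_1,p_2,p_3)=(2,3,n)$, so that $\mu_1=t/(1+t)$ and $\mu_2=t(1+t)/(1+t+t^2)$. Equation (0.2) becomes
$$(1+t)(t^3-1)=(t^n-1)(t+t^2-t^4),$$
which is $\chi_n(t)=0$. So $t=\lambda_n$.

Let $a,b$ be as in (0.1). Define rational functions $x_k$ of $(x_0,x_1)$ by $x_{k+1}(x_{k-1}+b)=x_k+a$. Put
$$u_k=\frac1{t^3-(1+t)x_k},\qquad v_k=u_{k-1}-t^2u_k.$$
The recurrence becomes
$$(1+t)u_{k-1}u_{k+1}=u_k\,(t^{-2}u_{k-1}+t^3u_{k+1}-1).$$
This is equivalent to the equality of the two fractions below, which we use to define $z_k$:
$$z_k=\frac{v_kv_{k+1}}{t\mu_2u_k}=\frac{v_k-tv_{k+1}+t}{(1+t)\mu_2}. \tag{A.1}$$

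The first expression gives $v_{k-1}/z_{k-1}-t^2v_{k+1}/z_k=t\mu_2$. Eliminating $v_{k\pm1}$ by means of the second, we find
$$\frac{v_k+t}{z_k}-\frac{v_k-1}{z_{k-1}}=1+t.$$
If $z_k\equiv z_{k-1}$, this would give $z_k\equiv1$. Then $u_{k+1}$ would be an affine function of $u_{k-1}$ and $u_k$, which it is not. So we may solve for $v_k$:
$$v_k=\frac{z_k+tz_{k-1}-(1+t)z_kz_{k-1}}{z_k-z_{k-1}}. \tag{A.2}$$

Substituting (A.2) into the second expression in (A.1), we obtain
$$\frac1{z_k-z_{k-1}}+\frac t{z_k-z_{k+1}}=\frac{\mu_1-(1+t-\mu_2)z_k}{z_k(1-z_k)}=\frac{\mu_1}{z_k}+\frac{\mu_3}{z_k-1}.$$
This is (0.3) with $(r_1,r_2,r_3)=(0,\infty,1)$, and a real Möbius transformation makes the three points finite.

By (A.2) and (A.1), the pair $(z_0,z_1)$ determines $v_1$, then $v_0$ and $v_2$, and then $u_0$ and $u_1$, all rationally. So $\Phi(x_0,x_1)=(z_0,z_1)$ is the required birational conjugacy.
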